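\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,a4wide,hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\k}{\mathbf{k}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\tB}{\widetilde{\mathcal{B}}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\thick}{\operatorname{thick}}
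\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Arg}{\operatorname{Arg}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ot}{\otimes}
\newcommand{\Lot}{\otimes^{\mathbb{L}}}
\newcommand{\la}{\lambda}

\title[Exact Lagrangians in pairs of pants]{Exact Lagrangians in higher dimensional pairs of pants and complements of hyperplanes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed exact Lagrangian in the $n$-dimensional pair-of-pants is homotopy equivalent to a torus, and that up to shifts and local systems these Lagrangians give exactly $\binom{n+2}{2}$ objects of the Fukaya category. No assumption is made on the Maslov class or on orientability. More generally, a closed exact Lagrangian in the complement of an arbitrary hyperplane arrangement in $\C\P^n$ either is a homotopy torus, linked with the hyperplanes in the same way as a Clifford torus, or has first Betti number at least $n+3$. For $n\ge 2$, the complement of generic hyperplanes contains only homotopy tori precisely when there are at most $n+3$ hyperplanes. The proofs combine the computation of wrapped Fukaya categories by Lekili and Polishchuk with a study of the torus action on thick subcategories of the mirror.
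\end{abstract}

\maketitle

\section{Introduction}

One reason for proving homological mirror symmetry is that it turns questions about Lagrangian submanifolds into questions about modules. The first such question is which closed exact Lagrangians a given Liouville manifold contains. For a cotangent bundle the answer is known up to homotopy: each of them is homotopy equivalent to the base (\cite{FSS}, \cite{Ab2}, \cite{Kr}). Elsewhere one usually has to assume that the Maslov class vanishes, since otherwise the Lagrangian is not an object of the $\Z$-graded category in which mirror symmetry is stated.

In \cite{LP1}, Lekili and Polishchuk computed the wrapped Fukaya category of the complement $M_{n,k}$ of $k+1$ generic hyperplanes in $\P^n$. The manifold $\PP_n=M_{n,n+1}$ is the $n$-dimensional pair-of-pants, from which smooth hypersurfaces of projective space are assembled \cite{Mi}. In this case they obtained an equivalence
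\begin{equation}\label{hms}
\WW(\PP_n)\simeq D^b(R),\qquad R=\k[x_1,\ldots,x_{n+1}]/(x_1\cdots x_{n+1}).
\end{equation}
We use their computation to determine the closed exact Lagrangians of $\PP_n$, with no hypothesis on the Maslov class, and then pass to arbitrary arrangements.

The idea can be seen for the $3$-punctured sphere $\PP_1$. Every embedded exact circle $L$ is parallel to a puncture. In particular, the map $H^1(\PP_1)\to H^1(L)$ has a kernel. Here is an explanation of the latter fact which does not use the dimension of $L$. The two-dimensional torus $\T=H^1(\PP_1;\k^*)$ acts on the Fukaya category by tensoring with local systems, and on the mirror curve $\{x_1x_2=0\}$ by rescaling the coordinates. Every point of this curve has an infinite stabilizer. From any nonzero perfect complex of finite length one can build, by cones and direct summands, a nonzero complex fixed by one of these stabilizers. On the other hand, everything built in this way from an \emph{embedded} exact $L$ is a complex of local systems on $L$ with unipotent monodromy. Such an object is fixed by $\xi\in\T$ only if $\xi$ is trivial on $L$. Thus, infinitely many $\xi$ are trivial on $L$.

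Gradings play no role here, and the same reasoning works in $\PP_n$. A kernel of $H^1(\PP_n)\to H^1(L)$ then allows us to put one hyperplane back while keeping $L$ exact. This makes $L$ an exact Lagrangian in $(\C^*)^n=T^*T^n$.

\subsection{New results}

Let $H_i=\{\ell_i=0\}$, $i=0,\ldots,k$, be distinct hyperplanes in $\P^n$, and let $M$ be their complement, with the Liouville structure of an affine variety. All Lagrangians below are embedded and connected.

\begin{thm}\label{pants-thm}
Every closed exact Lagrangian $L\subset\PP_n$ is homotopy equivalent to $T^n$. There is a unique pair $\{i,j\}\subset\{0,\ldots,n+1\}$ such that $\ell_i/\ell_j:L\to\C^*$ is null-homotopic, and each of the $\binom{n+2}{2}$ pairs occurs. Two Lagrangians with the same pair are isomorphic in the Fukaya category, up to a shift and a rank one local system.
\end{thm}

\begin{definition}\label{toral-def}
A closed exact Lagrangian $L\subset M$ is \emph{toral} if the hyperplanes can be divided into $n+1$ nonempty blocks so that
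\begin{enumerate}
\item[(a)] $\ell_i/\ell_j$ is null-homotopic on $L$ if and only if $H_i$ and $H_j$ are in the same block;
\item[(b)] any $n+1$ hyperplanes, one from each block, are in general position, $L$ is exact in their complement $(\C^*)^n$, and $L\to(\C^*)^n$ is a homotopy equivalence.
\end{enumerate}
\end{definition}

The model is the Clifford torus, with each block clustered around a coordinate hyperplane. Let $r(L)\le b_1(L)$ denote the rank of $H^1(M;\R)\to H^1(L;\R)$. A toral Lagrangian has $r(L)=n$.

\begin{thm}\label{main-thm}
Let $M$ be the complement of an arbitrary arrangement of hyperplanes in $\P^n$, and let $L\subset M$ be a closed exact Lagrangian. Then either $L$ is toral, or $r(L)\ge n+3$. In particular, if $b_1(L)\le n+2$ then $L$ is homotopy equivalent to $T^n$.
\end{thm}

The arrangement need not be generic or real. For example, the theorem applies to symmetric powers of punctured spheres, to the moduli spaces $\mathcal{M}_{0,n+3}$, and to spaces of ordered configurations in $\C$. The bound on $r(L)$ is optimal, and we obtain the exact threshold for the manifolds studied in \cite{LP1}.

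\begin{thm}\label{sharp-thm}
The manifold $M_{n,k}$ contains a closed exact Lagrangian which is not homotopy equivalent to a torus if and only if $n\ge 2$ and $k\ge n+3$. For $n\ge2$ and $k=n+3$, such a Lagrangian has $r(L)=n+3$.
\end{thm}

Some consequences are collected in Corollary \ref{final-cor}. For instance, the homology classes of exact Lagrangian homotopy tori in $M_{n,k}$, taken up to sign, are counted by the Stirling number $\left\{ {k+1\atop n+1}\right\}$. We do not classify Lagrangians up to Hamiltonian isotopy, and we do not classify the non-toral ones.

\subsection{Relation to other works}

Mirror symmetry for $\PP_n$ was studied by Sheridan \cite{Sh} and Nadler \cite{Na} before \cite{LP1}. Further hyperplane complements are treated in \cite{LP2} and \cite{LLLM}. These papers compute categories. To our knowledge, the closed exact Lagrangians of $\PP_n$ had not been determined for any $n\ge2$.

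For Lagrangians which are graded as in \eqref{hms}, the Floer-theoretic part of Theorem \ref{pants-thm} follows from \eqref{hms} by the familiar argument with negative $\Ext$ groups (see \cite{FSS}). The difficulty is that nothing forces a Lagrangian to be graded in this way, and Theorem \ref{sharp-thm} shows that with more hyperplanes the conclusion does fail. For classification results in plumbings and Milnor fibres, see \cite{AS}, \cite{Ri}, \cite{Se2}. The theorem of Abouzaid and Kragh for $T^*T^n$ is an input to our proof. Note that its analog for Hamiltonian isotopy is reported to fail for some cotangent bundles \cite{OA}.

Several of our tools come from elsewhere. Torus actions on Fukaya categories were used to constrain Lagrangians by Seidel \cite{Se2}, and thick subcategories were used to constrain Weinstein subdomains by Lazarev and Sylvan \cite{LS}. For $k=n+1$, Theorem \ref{B-thm} is an ungraded relative of the classification of thick subcategories over a hypersurface by their supports \cite{Ta}. The reduction in Sec.\ \ref{net-sec} is the method of Gelfand and Ponomarev \cite{GP}, in the form given to it in \cite{HKK}. The examples in Sec.\ \ref{example-sec} use Lagrangian surgery \cite{Po}; for related constructions see \cite{AG}, \cite{Ke}.

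Sec.\ \ref{review} recalls the Liouville structures and the results of \cite{LP1} that we need. In Sec.\ \ref{A-sec} we show how to change the arrangement while keeping a Lagrangian exact, and we turn a Lagrangian into a module over an explicit algebra. In Sec.\ \ref{B-sec} we prove that, for $k=n+1$ and $k=n+2$, every such module generates one with an infinite stabilizer. The three theorems are proved in Sec.\ \ref{class-sec}.

\medskip
\noindent
{\it Conventions}. The coefficient field $\k$ is the algebraic closure of $\mathbb{F}_2$, so there are no signs and no orientations are needed. We write $[i,j]$ for an interval of integers, $Q=\k[x_1,\ldots,x_k]$, $x_I=\prod_{i\in I}x_i$ and $W=x_{[1,k]}$. We denote by $\thick(E)$ the smallest full triangulated subcategory which contains $E$ and is closed under direct summands. Fukaya categories are taken triangulated and split-closed.

\section{A brief review of hyperplane complements and their Fukaya categories}\label{review}

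\subsection{Liouville forms}\label{liouville-sec}

An exhausting strictly plurisubharmonic function $\phi$ on $M$ defines a Liouville form $\la_\phi=-d\phi\circ J$. Composing $\phi$ with a convex function, which can be taken to be the identity on any given sublevel set, makes this form complete. The resulting Liouville manifold does not depend on $\phi$, up to an exact symplectomorphism isotopic to the identity \cite[Ch.\ 11]{CE}. An exact Lagrangian in $M$ means one in this Liouville manifold. In particular, a closed Lagrangian on which some $\la_\phi$ is exact is such a Lagrangian. Generic arrangements with given $n$ and $k$ form a connected family with a simultaneous normal crossing compactification, so they all give the same Liouville manifold $M_{n,k}$ (see \cite[Sec.\ 4]{Se1}).

A \emph{weight} is a vector $a=(a_0,\ldots,a_k)$ with $a_i\ge0$ and $\sum a_i=1$. Let $M_a\supset M$ be the complement of those $H_i$ for which $a_i>0$. The function
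$$\phi_a=\log\|z\|-\sum_i a_i\log|\ell_i(z)|$$
is exhausting and strictly plurisubharmonic on $M_a$. Set $\la_a=\la_{\phi_a}$. Then $d\la_a$ is the Fubini--Study form for every $a$, and on $M$ we have
\begin{equation}\label{weight-eq}
\la_a-\la_b=\sum_i(b_i-a_i)\,d\arg\ell_i .
\end{equation}
The classes of the closed forms $\sum c_i\,d\arg\ell_i$ with $\sum c_i=0$ identify $H^1(M;\R)$ with the space of such vectors $c$. The meridians $\ga_1,\ldots,\gamma_k$ of $H_1,\ldots,H_k$ form a basis of $H_1(M;\Z)$.

The critical locus of $\phi_a$ is semi-algebraic, so $\phi_a$ has finitely many critical values. Hence, if all $a_i$ are positive, the Liouville flow moves any closed exact Lagrangian to a \emph{$\la_a$-exact} one, that is, a Lagrangian in $M$ on which $\la_a$ is exact. We make this normalization whenever it is convenient. In Definition \ref{toral-def}(b), exactness refers to a weight supported on the chosen hyperplanes.

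\subsection{Fukaya categories}

Let $k>n$, and identify $M_{n,k}$ with $\Sym^n(\P^1\setminus\{p_0,\ldots,p_k\})$ as in \cite[Sec.\ 2]{LP1}. Choose disjoint arcs $L_0,\ldots,L_k$ forming a polygon, where $L_i$ joins $p_i$ to $p_{i+1}$ and the indices are taken modulo $k+1$. Each $n$-element subset $S\subset[0,k]$ gives a Lagrangian $L_S=\prod_{i\in S}L_i$. Put two stops at $p_0$, one on each side of the polygon, and let $T_1,T_2$ be small arcs around them. The following statements are contained in \cite[Thms.\ 3.2.5, 3.3.1, 5.2.1, Cor.\ 3.2.6, Prop.\ 3.3.3]{LP1}, which build on \cite{Au} and \cite{GPS}.

\begin{thm}[Lekili--Polishchuk]\label{LP-thm}
For a suitable grading structure the following hold.

\noindent
(i) The objects $L_S$ generate the partially wrapped Fukaya category. Their endomorphism algebra $\cA$ is concentrated in degree $0$ and is an algebra over $Q/(W)$. The element $x_i$ corresponds to the Reeb orbit around $p_i$.

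\noindent
(ii) The category $\WW(M_{n,k})$ is the quotient of $\Perf(\cA)$ by the objects $T_1\times L_X$ and $T_2\times L_X$, where $|X|=n-1$. If $j_1<\ldots<j_s$ is the complement of $X$ in $[0,k]$, these objects are complexes
$$L_{X\cup\{j_1\}}\xrightarrow{u}\ldots\xrightarrow{u}L_{X\cup\{j_s\}},\qquad
L_{X\cup\{j_s\}}\xrightarrow{v}\ldots\xrightarrow{v}L_{X\cup\{j_1\}}.$$
When $p-1,p\notin X$, the maps between $L_{X\cup\{p-1\}}$ and $L_{X\cup\{p\}}$ satisfy $uv=x_p$ and $vu=x_p$.

\noindent
(iii) Let $k=n+1$. The endomorphism algebra of $L_{[1,n]}$ in $\cA$ is $R=Q/(W)$, and $\Hom(L_{[1,n]},-)$ gives the equivalence \eqref{hms}.

\noindent
(iv) Let $k=n+2$, and set $S_i=[1,k-1]\setminus\{i\}$ for $i\in[1,k-1]$. Then in $\cA$ we have
$$\Hom(L_{S_i},L_{S_j})=Q/\bigl(x_{[1,\min(i,j)]},\,x_{[\max(i,j)+1,k]}\bigr)\cdot f_{ji},$$
where $f_{ji}$ is a Reeb chord or the identity. With $\langle i,j\rangle=[\min(i,j)+1,\max(i,j)]$, the compositions are
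\begin{equation}\label{comp-eq}
f_{lj}f_{ji}=x_{\langle i,j\rangle\cap\langle j,l\rangle}\,f_{li}.
\end{equation}
\end{thm}

The grading structure is the one for which all $x_i$ have degree $0$. For $k=n+1$ it is given by the volume form with logarithmic poles along $H_1,\ldots,H_{n+1}$ (compare \cite[Sec.\ 1.2]{LP2}).

We mostly use the ungraded category $\WW^u(M)$, in which a complex is a vector space with a square zero endomorphism. Every closed exact Lagrangian is an object of it. The generation theorem \cite[Thm.\ 1.1]{CDGG} does not require gradings, so $\WW^u(M)$ is generated by cocores. These are contractible, hence gradable. Therefore, $\WW^u(M)$ is the split-closed triangulated envelope of $\WW(M)$ with its grading forgotten.

Similarly, for an algebra $A$ we write $\Perf^u(A)$ for $\thick(A)$ in the derived category of ungraded differential $A$-modules. Then $\WW^u(M_{n,k})$ is the split closure of the quotient of $\Perf^u(\cA)$ by the objects in (ii). In particular, $x_1,\ldots,x_k$ act on $\WW^u(M_{n,k})$ as endomorphisms of the identity functor, and their product is zero.

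\section{A-side}\label{A-sec}

\subsection{Changing the arrangement}

The first part of the next lemma is Carath\'eodory's argument from convex geometry.

\begin{lem}\label{weight-lem}
Let $L\subset M$ be a closed $\la_a$-exact Lagrangian.

\noindent
(i) There is a weight $b$ such that $L$ is $\la_b$-exact and $H^1(M_b;\R)\to H^1(L;\R)$ is injective.

\noindent
(ii) Replace each $\ell_i$ by one or several linear forms sufficiently close to it, and divide $a_i$ among them. Then $L$ is exact for the new arrangement and weight. If $\ell'$ is one of the forms replacing $\ell_i$, then $\ell'/\ell_i$ is null-homotopic on $L$.
\end{lem}

\begin{proof}
(i) Among the weights for which $L$ is exact, choose $b$ with the smallest support. Suppose that a nonzero $c\in H^1(M_b;\R)$ vanishes on $L$. The vector $c$ is supported in the support of $b$, and $\sum c_i=0$. For a suitable $t$, the vector $b+tc$ is therefore a weight with smaller support. By \eqref{weight-eq}, $L$ is $\la_{b+tc}$-exact, a contradiction.

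(ii) Since $L$ is compact, $\ell'/\ell_i$ is close to $1$ on $L$, so $d\arg(\ell'/\ell_i)$ is exact on $L$. The Liouville form changes by a linear combination of such forms.
\end{proof}

\begin{lem}\label{few-lem}
Let $L$ be a closed $\la_b$-exact Lagrangian, where $b$ is supported on at most $n+1$ hyperplanes. Then there are exactly $n+1$ of them, they are in general position, and $L\to M_b\simeq(\C^*)^n$ is a homotopy equivalence. The Maslov class of $L$ with respect to the invariant volume form of $(\C^*)^n$ vanishes.
\end{lem}

\begin{proof}
If the corresponding forms $\ell_i$ do not span the space of all linear forms, then $M_b$ is the product of an affine variety with $\C$. In the completion of such a product every compact set is displaceable, so there are no closed exact Lagrangians \cite{Gr}. Thus, $M_b\simeq(\C^*)^n$, with completion $T^*T^n$. By \cite{Ab2} and \cite{Kr}, a closed exact Lagrangian in a cotangent bundle has vanishing Maslov class and its inclusion is a homotopy equivalence.
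\end{proof}

\subsection{Twisting by local systems}

The torus $\T=\Hom(H_1(M;\Z),\k^*)$ acts on $\WW(M)$ and on $\WW^u(M)$. An element $\xi$ acts by the autoequivalence $\tau_\xi$ of tensoring with the corresponding local system. The next lemma is where the Floer theory uses that $L$ is embedded.

\begin{lem}\label{unipotent-lem}
Let $L\subset M$ be a closed exact Lagrangian. Suppose that a nonzero object $E\in\thick(L)\subset\WW^u(M)$ satisfies $\tau_\xi E\simeq E$. Then $\xi$ is trivial on $L$.
\end{lem}

\begin{proof}
The full $A_\infty$-subcategory formed by local systems on $L$ is quasi-equivalent to the dg-category of these local systems, with morphisms given by cochains on $L$ (see \cite{Ab1} and the appendix to \cite{Ab2} on Floer and classical cohomology). This comparison takes place near $L$ and does not involve a grading of $L$ in $M$. Hence, $\thick(L\oplus\tau_\xi L)$ embeds in the ungraded derived category of sheaves on $L$, with $L$ and $\tau_\xi L$ going to $\k_L$ and $\xi|_L$.

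The cohomology sheaf of an object of $\thick(L)$ is an iterated extension of copies of $\k_L$, since such local systems are closed under subquotients and extensions. For an object of $\thick(\tau_\xi L)$ it is an iterated extension of copies of $\xi|_L$. The object $E$ lies in both subcategories, and its cohomology sheaf is nonzero. So $\xi|_L\simeq\k_L$.
\end{proof}

\subsection{Arcs avoiding a puncture}

Let $M=M_{n,k}$ with $k>n$. For a puncture $p_p$, let $G_p$ be the direct sum of those $L_S$ for which $S$ contains neither of the two arcs ending there. In particular, $G_0=\bigoplus_{S\subset[1,k-1]}L_S$.

\begin{prop}\label{avoid-prop}
For every closed exact Lagrangian $L\subset M_{n,k}$ there exists $p$ such that $L\in\thick(G_p)$ in $\WW^u(M_{n,k})$.
\end{prop}

\begin{proof}
The ring $\End(L)=H^*(L;\k)$ is finite dimensional and local, and $x_1\cdots x_k$ acts on $L$ by zero. So $x_p$ is nilpotent on $L$ for some $p\in[1,k]$.

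We claim that $x_p$ is invertible on every object of $\WW^u(M_{n,k})/\thick(G_p)$. It is enough to check this on the $L_S$. If $S$ contains neither $p-1$ nor $p$, then $L_S$ is zero in the quotient.

Suppose that $S$ contains exactly one of them, and set $X=S\setminus\{p-1,p\}$. Both complexes of Theorem \ref{LP-thm}(ii) are zero objects, and all their terms except $L_{X\cup\{p-1\}}$ and $L_{X\cup\{p\}}$ vanish in the quotient. So the maps $u$ and $v$ between these two terms become isomorphisms, and $x_p$ is invertible on both.

Finally, if $S$ contains both $p-1$ and $p$, take $X=S\setminus\{p\}$. The first complex shows that $L_S$ is generated by the $L_{X\cup\{j\}}$ with $j\notin S$, and these were treated in the previous case. This proves the claim.

In the quotient, $x_p$ is both nilpotent and invertible on $L$. Hence, $L$ is zero there.
\end{proof}

The polygon of arcs has a cyclic symmetry, and $\WW^u(M_{n,k})$ does not depend on the stops or on the grading structure. So we can relabel the punctures and apply Theorem \ref{LP-thm} again, now with the stops at the puncture given by Proposition \ref{avoid-prop}. Thus, it suffices to understand $G_0$. Let $\BB\subset\cA$ be the endomorphism algebra of $G_0$ in the partially wrapped category. For $k=n+1$ and $k=n+2$ it is given by Theorem \ref{LP-thm}(iii),(iv). In these cases $\BB\simeq\BB^{op}$, so we may work with left modules.

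\begin{lem}\label{yoneda-lem}
Let $k=n+1$ or $k=n+2$. The functor $\Hom(G_0,-)$ is an equivalence from $\thick(G_0)\subset\WW^u(M_{n,k})$ to $\Perf^u(\BB)$. It takes $\tau_\xi$ to the twist by an automorphism of $\BB$ which fixes the idempotents and multiplies $x_i$ by $\xi(\gamma_i)$. For $k=n+2$, we can arrange that this automorphism multiplies $f_{i,i-1}$ by $\xi(\gamma_i)$ and fixes $f_{i-1,i}$.
\end{lem}

\begin{proof}
The arcs $L_1,\ldots,L_{k-1}$ are disjoint from $T_1,T_2$ and have no ends at $p_0$. So there are no intersections or Reeb chords between them, and Auroux's description of morphisms (see \cite[Sec.\ 2]{LP1}) gives $\hom(G_0,T_i\times L_X)=0$. Therefore, removing the stops does not change the endomorphisms of $G_0$, and we get the equivalence.

The $L_S$ are contractible. Joining them to a base point by paths, we get an $H_1(M;\Z)$-grading on the $A_\infty$-algebra of $G_0$, and $\tau_\xi$ acts on each homogeneous component by the value of $\xi$. Reeb chords are homogeneous, and $\deg x_i=\gamma_i$ (see \cite[Sec.\ 5.3]{LP1}). The minimal model can be constructed compatibly with this grading, and it is $\BB$, since the cohomology is concentrated in degree $0$. For $k=n+2$ we choose the paths one after another so that each $f_{i-1,i}$ has degree $0$. Then \eqref{comp-eq} gives $\deg f_{i,i-1}=\gamma_i$.
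\end{proof}

\section{B-side}\label{B-sec}

Throughout this section $k=n+1$ or $k=n+2$. We identify $\T$ with $(\k^*)^k$, acting on $Q$ by rescaling the $x_i$, and we write $\tau_\xi$ for the twist of modules by $\xi$. Our goal is the following result.

\begin{thm}\label{B-thm}
Let $E\in\Perf^u(\BB)$ have nonzero finite dimensional cohomology. Then $\thick(E)$ contains a nonzero object $E'$ such that $\tau_\xi E'\simeq E'$ for infinitely many $\xi\in\T$.
\end{thm}

\subsection{A free cover of $\BB$}

We present $\BB$ as a quotient of an algebra $\tB$ which is free of finite rank over $Q$. For $k=n+1$, set $\tB=Q$. For $k=n+2$, set
$$\tB=\bigoplus_{i,j\in[0,k]}Q\cdot f_{ji},$$
with the product \eqref{comp-eq} and with idempotents $e_i=f_{ii}$. One can think of $f_{ji}$ as the straight path from $i$ to $j$ on the segment $[0,k]$, where going back and forth along the edge $[m-1,m]$ amounts to multiplying by $x_m$. We have
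$$f_{j0}f_{0i}=x_{[1,\min(i,j)]}f_{ji},\qquad f_{jk}f_{ki}=x_{[\max(i,j)+1,k]}f_{ji},$$
so $\BB=\tB/(e_0,e_k)$. In both cases the formulas of Lemma \ref{yoneda-lem} define an action of $\T$ on $\tB$ which lifts the action on $\BB$.

\begin{lem}\label{tor-lem}
The left $\tB$-module $\BB$ is perfect, and there is an exact triangle of $\BB$-bimodules
$$\BB[d]\to\BB\Lot_{\tB}\BB\to\BB\to\BB[d+1],$$
where $d=1$ for $k=n+1$ and $d=3$ for $k=n+2$.
\end{lem}

\begin{proof}
For $k=n+1$ this follows from the resolution $0\to WQ\to Q\to\BB\to0$.

Let $k=n+2$. For $a,b\in\{0,k\}$, consider the two-sided ideal $I_{ab}=\tB f_{ab}\tB$. Its component $e_jI_{ab}e_i$ is the free $Q$-module generated by $f_{ja}f_{ab}f_{bi}$. So multiplication gives an isomorphism $\tB e_a\ot_Q e_b\tB\simeq I_{ab}$. In particular, as a left module, $I_{ab}$ is a finite direct sum of copies of $\tB e_a$.

Let $i\le j$, and set $\alpha=x_{[1,i]}$, $\delta=x_{[j+1,k]}$. By \eqref{comp-eq}, the components of $I_{00}$, $I_{kk}$, $I_{k0}$, $I_{0k}$ in $Qf_{ji}$ are the ideals
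$$(\alpha),\qquad(\delta),\qquad(\alpha\delta),\qquad(W).$$
For $i\ge j$ the same holds with $i,j$ interchanged in $\alpha,\delta$, and with the last two ideals interchanged. Hence,
$$I_{00}\cap I_{kk}=I_{0k}+I_{k0},\qquad I_{0k}\cap I_{k0}=W\tB.$$
Splicing the two Mayer--Vietoris sequences, we get an exact sequence of bimodules
$$0\to W\tB\to I_{0k}\oplus I_{k0}\to I_{00}\oplus I_{kk}\to\tB\to\BB\to0,$$
which is a finite projective resolution of $\BB$ as a left module. Since $\BB e_0=\BB e_k=0$, the functor $\BB\ot_{\tB}-$ kills the two terms made of the $I_{ab}$. So $\Tor^{\tB}_q(\BB,\BB)$ vanishes for $q\ne0,3$, and for $q=0,3$ it is isomorphic to $\BB$ as a $\tB$-bimodule, hence as a $\BB$-bimodule. The required triangle is given by truncation.
\end{proof}

\subsection{Differential modules over the fibre}\label{net-sec}

For $k=n+2$, the fibres of $\tB$ over $\Spec Q$ will turn out to be Morita equivalent to the following algebras. Let $\Gamma_m$ have the basis $(f_{ji})_{i,j\in[0,m]}$, with $e_i=f_{ii}$ and
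$$f_{lj}f_{ji}=\begin{cases}f_{li}&\text{if } i\le j\le l\ \text{ or }\ i\ge j\ge l,\\ 0&\text{otherwise.}\end{cases}$$
This is a gentle algebra, and the next statement reflects the fact that its band objects move in one-parameter families. We give a complete proof, since we need it without gradings.

\begin{prop}\label{band-prop}
Let a torus $\T'$ act on $\Gamma_m$, rescaling each $f_{ji}$ by a character. Let $F\in\Perf^u(\Gamma_m)$ be such that $e_0F$ and $e_mF$ are acyclic. Then $F$ is a finite direct sum of objects, each of which is fixed up to isomorphism by the kernel of some character of $\T'$.
\end{prop}

\begin{proof}
{\it Step 1: matrices.} We can represent $F$ by a finitely generated projective module $P$ with a square zero endomorphism $\partial$. This is clear for iterated cones of free modules. It passes to their direct summands, because the endomorphisms of such a cone in the derived category form a quotient of the finite dimensional algebra of its strict endomorphisms, and idempotents lift along such quotients.

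If $\partial$ is nonzero modulo the radical, then $P$ contains a contractible submodule $P'\oplus\partial P'$ which is a direct summand as a module, and we divide by it. So we can assume that $\partial$ vanishes modulo the radical. Passing to direct summands, we can also assume that $(P,\partial)$ is indecomposable, so that its ring of strict endomorphisms is local.

Write $P=\bigoplus_i\Gamma_me_i\ot V_i$ and $V=\bigoplus_iV_i$. An endomorphism of the module $P$ is the same as a pair $(g^+,g^-)$ of block triangular operators on $V$ with a common diagonal part, where $g^+(V_i)\subset\bigoplus_{j\ge i}V_j$ and $g^-(V_i)\subset\bigoplus_{j\le i}V_j$. Such pairs are composed componentwise. Thus, $\partial=(\partial^+,\partial^-)$, where $\partial^\pm$ are strictly triangular and have square zero. We have $e_0P=(V,\partial^+)$ and $e_mP=(V,\partial^-)$, so both are acyclic. The twist $\tau_\xi$ multiplies each block of $\partial^\pm$ by the value of a character.

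By Gaussian elimination (the normal form of \cite{Ba}), after conjugating $\partial^+$ by a block unipotent operator, there are decompositions
$$V_i=\bigoplus_{j\ne i}V_i^j$$
such that, for $i<j$, the operator $\partial^+$ maps $V_i^j$ isomorphically onto $V_j^i$ and kills $V_j^i$. This conjugation is an isomorphism of the form $(g^+,1)$, so it does not affect $\partial^-$. We normalize $\partial^-$ in the same way, using a second set of decompositions.

{\it Step 2: nets.} By a \emph{net} we mean the following data (a special case of the nets of \cite{HKK}):
\begin{itemize}
\item finitely many nonzero finite dimensional spaces, each with two finite filtrations;
\item a partition of the set of nonzero graded pieces of all these filtrations into ordered pairs $(U,U')$;
\item an isomorphism $\psi:U\to U'$ for each pair.
\end{itemize}
A \emph{rescaling} multiplies each $\psi$ by a nonzero scalar. A morphism between two rescalings of a net is a collection of linear maps which preserve both filtrations and intertwine the isomorphisms $\psi$.

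Arrange the summands of $V_i$ in the order
$$V_i^{i+1},\ldots,V_i^m,V_i^0,\ldots,V_i^{i-1},$$
and filter $V_i$ by the sums of final segments of this list. Pair $V_i^j$ with $V_j^i$ by means of $\partial^+$. The operator $\partial^-$ gives a second filtration and pairing by the symmetric rule. We get a net $N$ on the nonzero spaces $V_i$, and $\tau_\xi$ rescales it by characters.

We claim that the diagonal parts of the morphisms $\tau_\xi P\to\tau_{\xi'}P$ are exactly the morphisms between the corresponding rescalings of $N$. The conditions on $g^+$ and $g^-$ can be examined separately. Both differentials on the $+$ side are direct sums of two-dimensional pieces. Consider a piece $v\mapsto w$ of the source, with $v\in V_i$, $w\in V_j$, and a piece $v'\mapsto w'$ of the target, with $v'\in V_{i'}$, $w'\in V_{j'}$. A chain map between them has the form
$$v\mapsto av'+bw',\qquad w\mapsto aw'.$$
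Triangularity allows $a\ne0$ exactly when $i'\ge i$ and $j'\ge j$, and allows $b\ne0$ exactly when $j'\ge i$. The diagonal part records $v\mapsto av'$ if $i'=i$, records $w\mapsto aw'$ if $j'=j$, and records $v\mapsto bw'$ if $j'=i$. These are precisely the components which go forward in our list. The same coefficient is recorded twice only when $(i,j)=(i',j')$, which is the condition of intertwining $\psi$. This proves the claim.

Note that a morphism is invertible as soon as its diagonal part is. So passing from the twists of $P$ to the rescalings of $N$ is a full functor which reflects isomorphisms.

{\it Step 3: reduction.} From any net $N$ we construct a net $N'$. Its spaces are the first members $U$ of the pairs $(U,U',\psi)$ of $N$. Each graded piece of one filtration of a space inherits a filtration from the other one. So $U$ has an induced filtration, and a second one pulled back from $U'$ by $\psi$.

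Every nonzero graded piece of these new filtrations is identified, by the identity or by $\psi$, with a bigraded piece $\gr^+_a\gr^-_bZ$ of a space $Z$ of $N$. Each nonzero bigraded piece arises exactly twice, once from $\gr^+_aZ$ and once from $\gr^-_bZ$. This defines the pairs and the isomorphisms of $N'$. Rescaling $N$ rescales $N'$ by Laurent monomials in the scalars.

The functor $N\mapsto N'$ on rescalings is full and reflects isomorphisms. Indeed, a morphism of the reduced nets gives maps on all the graded pieces of $N$ which intertwine the $\psi$, preserve the induced filtrations, and agree on bigraded pieces. Two filtrations of a space can be split simultaneously, say $Z=\bigoplus Z_{ab}$. An operator preserving both is a matrix with arbitrary blocks $Z_{ab}\to Z_{a'b'}$ for $a'\ge a$, $b'\ge b$. The maps on $\gr^+$ prescribe the blocks with $a'=a$, the maps on $\gr^-$ prescribe those with $b'=b$, and the two prescriptions agree on the diagonal blocks. So a lift exists, and it is invertible if its diagonal blocks are.

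The sum of the dimensions of the spaces is the same for $N$ and $N'$. The number of spaces of $N'$ is half the number of nonzero graded pieces of $N$. So it is larger than the number of spaces of $N$, unless each filtration of $N$ has only one nonzero graded piece. Thus, after finitely many reductions we reach a net $N_\infty$ whose filtrations are all trivial. Such a net is a disjoint union of cycles of isomorphisms.

The ring $\End(N_\infty)$ is a quotient of the local ring $\End(P,\partial)$, so there is only one cycle. The twist $\tau_\xi$ multiplies its monodromy by $\chi(\xi)$ for some character $\chi$ of $\T'$. If $\chi(\xi)=1$ then $\tau_\xi N_\infty\simeq N_\infty$, and this isomorphism lifts to an isomorphism $\tau_\xi P\simeq P$.
\end{proof}

\subsection{Objects with infinite stabilizers}

\begin{proof}[Proof of Theorem \ref{B-thm}]
Choose an eigenvalue $y_1$ of $x_1$ on the cohomology of $E$. The cone of $x_1-y_1$ on $E$ again has nonzero finite dimensional cohomology. Choose an eigenvalue $y_2$ of $x_2$ on it, and so on. We get a point $y\in\k^k$ such that
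$$E_y=E\ot_Q\operatorname{Kos}(x_1-y_1,\ldots,x_k-y_k)$$
is a nonzero object of $\thick(E)$, where $\operatorname{Kos}$ is the Koszul complex. Let $m$ be the number of zero coordinates of $y$. The stabilizer $\T_y\subset\T$ is an $m$-dimensional torus, and it acts on $\tB_y=\tB/(x_1-y_1,\ldots,x_k-y_k)$.

By Lemma \ref{tor-lem}, $E$ is perfect over $\tB$. Hence,
$$F=\tB_y\Lot_{\tB}E$$
belongs to $\Perf^u(\tB_y)$. Since $\tB$ is free over $Q$, the objects $F$ and $E_y$ are isomorphic over $\tB$. Consider the functor
$$\Phi:D\mapsto\BB\Lot_{\tB}D$$
from differential $\tB_y$-modules to differential $\BB$-modules. It commutes with $\tau_\xi$ for $\xi\in\T_y$. We have
$$\Phi(F)\simeq\BB\Lot_{\tB}E_y\simeq(\BB\Lot_{\tB}\BB)\Lot_{\BB}E_y .$$
By Lemma \ref{tor-lem}, this is an extension of $E_y$ by $E_y$, so it lies in $\thick(E)$. It is nonzero, because
$$\Hom_{\BB}(\BB\Lot_{\tB}E_y,E_y)=\Hom_{\tB}(E_y,E_y)\ne0.$$

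\noindent
{\it Case $k=n+1$.} Here $\tB_y=\k$, so $F$ is a sum of copies of $\k$ and is fixed by $\T_y$. The element $W$ acts on the cohomology of $E_y$ by zero and on that of $F$ by $W(y)$. So $W(y)=0$ and $m\ge1$. We take $E'=\Phi(F)$.

\noindent
{\it Case $k=n+2$.} If $y_l\ne0$ then $f_{l,l-1}$ and $f_{l-1,l}$ make the idempotents $e_{l-1}$ and $e_l$ isomorphic in $\tB_y$. This divides $[0,k]$ into $m+1$ intervals. Choose one index in each, and let $e$ be the sum of the corresponding idempotents. By \eqref{comp-eq}, we have $e\tB_ye\simeq\Gamma_m$. The functor $D\mapsto eD$ is a Morita equivalence, compatible with $\T_y$.

Since $e_0$ and $e_k$ act on $E_y$ by zero, the components of $eF$ at the first and the last vertex of $\Gamma_m$ are acyclic. As $F\ne0$, this forces $m\ge2$. By Proposition \ref{band-prop}, $F$ is a direct sum of objects $F_\alpha$, each fixed by the kernel of a character of $\T_y$. These kernels are infinite because $m\ge2$. We take $E'=\Phi(F_\alpha)$ for any $\alpha$ such that this object is nonzero.
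\end{proof}

\begin{rmk}
The Gale dual of $k+1$ generic hyperplanes in $\P^n$ is an arrangement in $\P^{k-n-1}$. Its complement is a point for $k=n+1$ and a punctured sphere for $k=n+2$. This matches the fibre algebras $\k$ and $\Gamma_m$, as one would expect from the Koszul dualities of \cite{BLPW} and \cite{OS}, and it suggests why the argument stops at $k=n+2$. We do not use this interpretation.
\end{rmk}

\section{Classification of exact Lagrangians}\label{class-sec}

\subsection{Pairs of pants}

\begin{prop}\label{kernel-prop}
Let $k=n+1$ or $k=n+2$. For every closed exact Lagrangian $L\subset M_{n,k}$, the map $H^1(M_{n,k};\R)\to H^1(L;\R)$ has a nonzero kernel.
\end{prop}

\begin{proof}
By Proposition \ref{avoid-prop}, after relabeling we have $L\in\thick(G_0)$. The corresponding object of $\Perf^u(\BB)$ is nonzero, and it has finite dimensional cohomology because $L$ is compact. By Lemma \ref{yoneda-lem} and Theorem \ref{B-thm}, some nonzero object of $\thick(L)$ is fixed by infinitely many $\xi\in\T$. By Lemma \ref{unipotent-lem}, all these $\xi$ are trivial on $L$. Therefore, the image of $H_1(L;\Z)$ has infinite index in $H_1(M_{n,k};\Z)$.
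\end{proof}

\begin{proof}[Proof of Theorem \ref{pants-thm}]
Let $b$ be a weight given by Lemma \ref{weight-lem}(i). By Proposition \ref{kernel-prop}, some coordinate of $b$ vanishes, and we may assume that $b_0=0$. By Lemma \ref{few-lem}, the inclusion of $L$ in the complement of $H_1,\ldots,H_{n+1}$ is a homotopy equivalence. In particular, the kernel of $H^1(\PP_n;\R)\to H^1(L;\R)$ is one-dimensional, so there is at most one pair as in the theorem.

By the same lemma, $L$ can be graded for the grading structure of Theorem \ref{LP-thm}. So it corresponds to an object $E\in D^b(R)$ with finite dimensional cohomology and with $\Ext^*(E,E)=H^*(L;\k)$. Since $\Ext^0(E,E)=\k$, the object $E$ is indecomposable, so it is supported at a single point $y$.

Let $s\le t$ be the lowest and the highest degrees in which $E$ has cohomology. There is a nonzero map $H^t(E)\to\k_y\to H^s(E)$, where $\k_y$ is the residue field. The composition
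$$E\to H^t(E)[-t]\to H^s(E)[-t]\to E[s-t]$$
is nonzero on cohomology. There are no $\Ext$ groups of negative degree, so $s=t$. Up to a shift, $E$ is thus a module with $\End(E)=\k$. The $x_i$ act on it by scalars, and so $E=\k_y$.

As $\Ext^*(\k_y,\k_y)$ is finite dimensional, $y$ is a smooth point of $\Spec R$. Hence, exactly one coordinate $y_i$ vanishes. The stabilizer of $y$ consists of those $\xi$ for which $\xi(\gamma_l)=1$ for all $l\in[1,n+1]\setminus\{i\}$. For such $\xi$ we have $\tau_\xi L\simeq L$, so $\xi$ is trivial on $L$ by Lemma \ref{unipotent-lem}. This means that $\ell_i/\ell_0$ is null-homotopic on $L$, and the pair of $L$ is $\{0,i\}$.

Let $L'$ be another closed exact Lagrangian with the pair $\{0,i\}$. By what we have proved, $L'$ is exact for a weight vanishing on one member of this pair. By \eqref{weight-eq}, weight can be moved freely between $H_0$ and $H_i$, so we can assume that this member is $H_0$. Then $L'$ corresponds, up to a shift, to $\k_{y'}$, where $y'_i$ is the only zero coordinate of $y'$. The points $y$ and $y'$ are in the same $\T$-orbit, so $L'$ is isomorphic to a shift of some $\tau_\xi L$.

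Finally, the Clifford torus is exact in the complement of the coordinate hyperplanes, taken with equal weights. Replacing one of them by two nearby hyperplanes and using Lemma \ref{weight-lem}(ii), we realize any given pair.
\end{proof}

\subsection{Arbitrary arrangements}

\begin{proof}[Proof of Theorem \ref{main-thm}]
Let $b$ be a weight given by Lemma \ref{weight-lem}(i), and let $I$ be its support. By Lemma \ref{weight-lem}(ii), we can perturb the hyperplanes $(H_i)_{i\in I}$ into general position while keeping $L$ exact and the restriction map on $H^1$ injective. So by Proposition \ref{kernel-prop}, $|I|$ is neither $n+2$ nor $n+3$. If $|I|\ge n+4$ then $r(L)\ge|I|-1\ge n+3$.

Otherwise, Lemma \ref{few-lem} shows that $|I|=n+1$ and that $L\to M_b$ is a homotopy equivalence. Let $j\notin I$. Since $H^1(M_b;\R)\to H^1(L;\R)$ is onto, there is a class $c\in H^1(M;\R)$ which vanishes on $L$, is supported on $I\cup\{j\}$, and has $c_j=1$. For small $\epsilon>0$, the weight $b+\epsilon c$ has support $I\cup\{j\}$, and $L$ is exact for it. After a perturbation these $n+2$ hyperplanes are generic. By Theorem \ref{pants-thm} and Lemma \ref{weight-lem}(ii), the ratio of two of their equations is null-homotopic on $L$. They cannot both belong to $I$. So $\ell_j/\ell_i$ is null-homotopic on $L$ for some $i\in I$, which is then unique.

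This divides the hyperplanes into $n+1$ blocks satisfying condition (a) of Definition \ref{toral-def}. Given one hyperplane in each block, move the weight $b_i$ to the chosen hyperplane in the block of $H_i$. By \eqref{weight-eq}, $L$ remains exact, and Lemma \ref{few-lem} gives condition (b).
\end{proof}

\begin{cor}\label{final-cor}
(i) A closed manifold embeds as an exact Lagrangian in $\PP_n$ if and only if it does so in $T^*T^n$.

\noindent
(ii) A collection of pairwise disjoint closed exact Lagrangians in $\PP_n$ has at most $\binom{n+2}{2}$ members.

\noindent
(iii) Every exact symplectomorphism of $\PP_n$ acts on $H^1(\PP_n;\Z)$, up to sign, by a permutation of the hyperplanes.

\noindent
(iv) The classes in $H_n(M_{n,k};\Z)/\pm1$ of exact Lagrangian homotopy tori are in bijection with the partitions of $[0,k]$ into $n+1$ nonempty blocks.

\noindent
(v) In the complement of any arrangement of lines in $\P^2$, every closed orientable exact Lagrangian is toral.
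\end{cor}

\begin{proof}
(i) An exact Lagrangian in $\PP_n$ is toral, hence exact in $(\C^*)^n$. Conversely, an exact Lagrangian in $T^*T^n$ can be rescaled into a Weinstein neighborhood of an exact torus in $\PP_n$.

(ii) Two Lagrangians with the same pair have nonzero Floer cohomology for a suitable local system, so they intersect.

(iii) The generators of the kernels of $H^1(\PP_n;\Z)\to H^1(L;\Z)$, for all $L$, are the classes $\frac{1}{2\pi}d\arg(\ell_i/\ell_j)$. They form a root system of type $A_{n+1}$, which the symplectomorphism must preserve. Every automorphism of this root system is a permutation up to sign.

(iv) By Theorem \ref{main-thm}, an exact homotopy torus is toral. Every partition occurs, by Lemma \ref{weight-lem}(ii) applied to the Clifford torus. The partition determines the map $H^1(M_{n,k};\Z)\to H^1(L;\Z)$ up to an automorphism of the target. Since $H^*(M_{n,k})$ is generated in degree $1$ (see \cite{OT}) and $H_n(M_{n,k};\Z)$ is free, it determines $\pm[L]$. Conversely, $H_*(L)\to H_*(M_{n,k})$ is injective, so a class $c\in H^1(M_{n,k})$ vanishes on $L$ exactly when $c\cap[L]=0$. Thus, $\pm[L]$ determines the partition.

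(v) The surface lies in $\C^2$, so its self-intersection is zero. Being orientable and Lagrangian, it has Euler characteristic zero. Hence, $b_1(L)=2$.
\end{proof}

\subsection{Lagrangians which are not tori}\label{example-sec}

We use the following form of Lagrangian surgery \cite{Po}.

\begin{lem}\label{surgery-lem}
Let $K_+$ and $K_-$ be closed Lagrangian surfaces in an exact symplectic manifold, meeting transversely in $s>0$ points. Suppose that $\la|_{K_\pm}=dh_\pm$, where $h_+=h_-$ at every intersection point. Then there is a closed connected embedded exact Lagrangian with Euler characteristic $\chi(K_+)+\chi(K_-)-2s$.
\end{lem}

\begin{proof}
Near an intersection point, choose Darboux coordinates in which the two surfaces are $\R^2$ and $i\R^2$ in $\C^2$. Write $\la=\la_0+dq$, where $\la_0$ is the radial Liouville form. It vanishes on both planes, so we can normalize $q$ so that $h_\pm=q$ near the origin.

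Choose an embedded curve $\sigma=\rho e^{i\vartheta}:\R\to\C^*$ with $-\pi/2<\vartheta\le\pi/2$ which, outside a small disc, comes in along the positive real axis and leaves along the positive imaginary axis. We can arrange that $\int\rho^2d\vartheta=0$: let $\vartheta$ first become slightly negative, and then increase it to $\pi/2$ at a much smaller radius. Since $\sigma$ and $-\sigma$ are disjoint, the set $\{\sigma(t)w\ |\ t\in\R,\ w\in S^1\subset\R^2\}$ is an embedded Lagrangian cylinder. It agrees with the two planes outside a small ball.

On this cylinder $\la_0=\frac12\rho^2d\vartheta$, which has a compactly supported primitive. So after we replace the two planes by the cylinder, the functions $h_\pm$ extend to a primitive of $\la$. We do this at all $s$ points.
\end{proof}

\begin{prop}\label{example-prop}
The complement of the six lines
$$XYZ(X+Y)(Y+Z)(Z+X)=0$$
in $\P^2$ contains a closed exact Lagrangian surface of Euler characteristic $-8$.
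\end{prop}

\begin{proof}
In the coordinates $z_1=X/Y$, $z_2=Y/Z$, $z_3=Z/X$, the complement is
$$M=\{z\in(\C^*)^3\ |\ z_1z_2z_3=1,\ z_j\ne-1\}.$$
Write $z_j=e^{\mu_j+i\theta_j}$, so that $\sum\mu_j=0$ and $\sum\theta_j\in2\pi\Z$. For any $\kappa>0$, the function $\phi=\sum_j(\mu_j^2/2-\kappa\log|1+z_j|)$ is exhausting and strictly plurisubharmonic on $M$, and
$$\la_\phi=\sum_j\mu_j\,d\theta_j-\kappa\sum_jd\arg(1+z_j).$$
Thus, $M$ is an open subset of $T^*T^2$, with the same symplectic form. For small $\epsilon>0$, consider the function
$$g=\sin\theta_1+\sin\theta_2+(1-\epsilon)\sin\theta_3$$
on $T^2$. Let $K_\pm$ be the tori on which $\sum\mu_j\,d\theta_j=\pm dg$.

For $\epsilon=0$, the torus $K_+$ is given by $\mu_j=\cos\theta_j-\frac13\sum_l\cos\theta_l$. Where $\theta_j=\pi$, the other two cosines add up to zero, so $\mu_j=-2/3$. Hence, for small $\epsilon$, we have $z_j\notin(-\infty,-1]$ on $K_+$, and similarly $z_j^{-1}\notin(-\infty,-1]$ on $K_-$. So both tori lie in $M$. Since $\prod(1+z_j)=\prod(1+z_j^{-1})$, the form $\la_\phi$ has the primitives
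$$h_+=g-\kappa\sum_j\Arg(1+z_j),\qquad h_-=-g-\kappa\sum_j\Arg(1+z_j^{-1})$$
on $K_+$ and $K_-$, where $\Arg$ is the principal value.

The tori meet over the critical points of $g$, where all $\mu_j$ vanish. There we can take $\theta_j\in(-\pi,\pi)$. Then $\Arg(1+z_j^{\pm1})=\pm\theta_j/2$, so
$$h_+-h_-=2g-\kappa\sum_j\theta_j .$$
The critical points are the solutions of $\cos\theta_1=\cos\theta_2=(1-\epsilon)\cos\theta_3$.

If $\theta_2=-\theta_1$, we get the two points $\pm(s,-s,0)$ with $\cos s=1-\epsilon$. At both of them $g=0$ and $\sum\theta_j=0$, so $h_+=h_-$.

If $\theta_2=\theta_1=t$, we get $\cos t=(1-\epsilon)\cos2t$. This quadratic equation for $\cos t$ has one root larger than $1$ and one root close to $-1/2$. It gives two points $\pm(t,t,2\pi-2t)$ with $t$ close to $2\pi/3$. At these points $g=\pm g_0$ with $g_0>0$, and $\sum\theta_j=\pm2\pi$. So $h_+=h_-$ there as well, provided we set $\kappa=g_0/\pi$.

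The Hessian of $g$ equals $\mp\sin s\,(d\theta_1^2-d\theta_2^2)$ at the first two points and is definite at the other two. Thus, $K_+$ and $K_-$ meet transversely in four points, and Lemma \ref{surgery-lem} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp-thm}]
For $n=1$ every closed Lagrangian is a circle. For $k\le n+2$ we have $r(L)\le k<n+3$, so $L$ is toral by Theorem \ref{main-thm}.

Let $n\ge2$, and let $K\subset M$ be the surface of Proposition \ref{example-prop}. The product $K\times T^{n-2}$ is an exact Lagrangian in $M\times(\C^*)^{n-2}$, and it is not homotopy equivalent to a torus. The variety $M\times(\C^*)^{n-2}$ is the complement of $n+4$ hyperplanes in $\P^n$. As in Sec.\ \ref{liouville-sec}, we can assume that the Lagrangian is $\la_a$-exact for a positive weight $a$. By Lemma \ref{weight-lem}(ii), it is then exact in $M_{n,k}$ for every $k\ge n+3$. Finally, for $k=n+3$, any closed exact Lagrangian which is not a homotopy torus satisfies $n+3\le r(L)\le k$ by Theorem \ref{main-thm}.
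\end{proof}

\end{document}
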